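\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\qed{\begin{flushright} {\bf q.e.d.} \end{flushright} }
\newcommand\prf{\noindent {\bf Proof :}  }
\newcommand\dk{\Delta(k)}
\newcommand\hh{{\{0,1\}^h}}
\newcommand\var{\mathrm{var}}

\begin{document}

\title{Implicit circuit evaluation, pool resolution and clause learning without restarts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define explicit sets $\dk$ of clauses asserting that an implicitly given
evaluation of a circuit without inputs is locally correct and yet ends with
a wrong value. If $N$ is the number of clauses, then $\dk$ has width
$O(\log N)$ and a resolution refutation of size polynomial in $N$.

We show that its refutations in pool resolution, in regWRTI and in regWRTL
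must have size $N^{\Omega(\log\log N/\log\log\log N)}$. Hence these
proof systems for clause learning without restarts do not polynomially
simulate resolution. This answers a question of Van Gelder and of Buss,
Hoffmann and Johannsen. The lower bound remains valid when fewer than
$N^{1/27}$ restarts are allowed.
\end{abstract}

Let $\Delta$ be an unsatisfiable set of clauses. A backtracking algorithm
refutes it by a depth-first search through a tree of partial assignments.
At an inner node it picks an unassigned variable and tries both values, and it
closes a branch when a clause is false there. The algorithm may have two
further abilities:
\begin{itemize}

\item {\em Learning:} it labels a finished node by a clause false at that node,
obtained by resolution from the labels of the children, and it may use this clause
to close later branches.

\item {\em Restarts:} it abandons the tree and begins a new one, keeping the
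learned clauses.

\end{itemize}
With neither ability we get tree-like resolution. With both we get the full
resolution system R, as every clause of a refutation can be learned in a tree of
its own. This remains true in much more realistic models of SAT solvers, by
Pipatsrisawat and Darwiche \cite{PD} and Atserias, Fichte and Thurley \cite{AFT}.
Learning without restarts has been formalized by Van Gelder \cite{VG} as
{\em pool resolution}, and by Buss, Hoffmann and Johannsen \cite{BHJ} as the systems
{\em regWRTI} and {\em regWRTL}.

Does any of these three systems polynomially simulate R? The question grew out
of the work of Beame, Kautz and Sabharwal \cite{BKS}. It was raised in
\cite{VG,BHJ} and is discussed as open in \cite{BBJ,BK,BN}.
The systems are exponentially stronger than regular resolution \cite{VG,BHJ}, and
they do simulate R if new variables may be added to the formula \cite{HBPV,BHJ}.
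The natural candidates for a separation were the formulas of \cite{AJPU} that are
hard for regular resolution, but Bonet, Buss and Johannsen \cite{BBJ} and
Buss and Ko\l odziejczyk \cite{BK} found short refutations of them.
The earlier lower bounds known to us for formulas easy in R need some additional
restriction, either on the width of learned clauses \cite{BHJ,BJ} or on the way
the algorithm makes its decisions \cite{MPR,LFVPG}.

We shall prove that the answer is negative, with no such restriction.
The gap we obtain is superpolynomial, though far from exponential.

Our construction resembles the treatment of circuit evaluation by
Kraj\'{\i}\v{c}ek \cite{Kra} in three respects: the circuit has
no inputs, its instructions are selected by the values of outside
variables, and the table to be checked is given implicitly by a much shorter
string. In $\dk$ one short string determines both the wiring of a long circuit
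and a purported table of its values. Every $h$-element set of variables,
for a suitable $h$, selects the wiring of many layers.
Resolution simply evaluates the circuit layer by layer. A search tree, however,
cannot resolve on a variable below a node that branches on it. We deduce that
a path leading backwards through a short refutation splits into few
stretches, each of which ignores some $h$ variables. Such a stretch can be stopped at the
next layer wired by those variables, and so the path cannot get through the circuit.

Some ingredients are borrowed. Replacing the variables of a deep
formula by parities of a few shared variables is Razborov's hardness
condensation \cite{Raz}, developed further in \cite{BeN,FPR}. The parities come
from the design of Nisan and Wigderson \cite{NW}. Making inferences depend on
variables needed elsewhere goes back to \cite{AJPU}. Random restrictions and
adversary arguments for width are standard, cf.\ \cite{BP,AD}.

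Section \ref{s1} defines the proof system and the sets $\dk$, Section \ref{s2}
analyses paths through a refutation, and Section \ref{s3} proves the lower bound.
At the end we say what the result does not cover and ask two questions.
The proof of the lower bound is self-contained.

\section{Formalization: pool refutations and sets $\dk$} \label{s1}

Logarithms are binary, a clause is a set of literals, and $\var(C)$ is the set of
variables of a clause $C$. It will be convenient to have one proof system that
includes the three named above and also allows restarts.

A {\em search tree} is a finite ordered binary tree in which every inner node $v$
has a variable $x_v$, and no variable occurs twice on a branch. The two edges
leaving $v$ are marked $x_v=0$ and $x_v=1$, in either order. Let $\rho_v$ be the
partial assignment read on the path from the root to $v$. The nodes of a sequence
of search trees are ordered tree by tree, and within a tree in post-order: the left
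subtree, then the right subtree, then the node itself.

An {\em $r$-pool refutation} of $\Delta$ is a sequence of $r$ search trees in
which some nodes $v$ carry clauses $C_v$, one of them the empty clause.
Each $C_v$ must be falsified by $\rho_v$ and must be justified in one of three ways:
\begin{enumerate}

\item[(a)] $C_v$ contains a clause of $\Delta$ as a subset,

\item[(b)] $C_u \subseteq C_v$ for an earlier node $u$,

\item[(c)] $v$ is an inner node, and both its children $u$ carry clauses with
$C_u \subseteq C_v \cup \{x_v, \neg x_v\}$.

\end{enumerate}
The {\em size} of the refutation is the number of nodes. We think of it as using
$r-1$ restarts.

\begin{lemma} \label{contain}
A refutation in pool resolution, in regWRTI or in regWRTL is a $1$-pool
refutation of the same size.
\end{lemma}

\prf

A regWRTL refutation \cite{BHJ} is an ordered tree of clauses with the empty
clause at the root. A leaf carries an initial clause, or a {\em lemma}, which is a
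clause occurring earlier in post-order. An inner node has a variable $x$ and carries
$$
(C_0 \setminus \{x\}) \cup (C_1 \setminus \{\neg x\})\ ,
$$
where $C_0, C_1$ are the clauses of its children. No variable is used twice on a
branch. Mark the edge leading to $C_0$ by $x=0$ and the other edge by $x=1$. By
induction from the root every $C_v$ is falsified by $\rho_v$. Leaves fall under
(a) or (b), and inner nodes under (c).

The system regWRTI only restricts which clauses may serve as lemmas. Pool
resolution is the case in which all inferences are ordinary resolutions. The
procedure in \cite{VG} may also pass the clause of one child on unchanged.
That falls under (b), and there too every clause is falsified by the current path
(it lies in the {\em pool}).

\qed

We now define the hard sets. Throughout, $k$ is a sufficiently large integer and
$$
d := k^4\ ,\qquad h := 2k^2\ ,\qquad t := 6k^2\ ,\qquad q := 2^{k^2}\ .
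$$
Fix a set $E$ of $d$ elements of the field $\mathbb{F}_q$. The variables are the
elements of $X := E \times \mathbb{F}_q$, so there are $n = dq \le 2^{2k^2}$ of them.
A {\em block} is the graph on $E$ of a polynomial of degree less than $t$.
There are $q^t = 2^{6d}$ blocks. Each has $d$ variables, and two different blocks
share fewer than $t$ variables.

Put
$$
P := \binom{n}{h} \le 2^{4d}\ \ \mbox{ and }\ \ L := 2^d P \le 2^{5d}\ .
$$
Let $H_1, \dots, H_L$ run cyclically through all $h$-element subsets of $X$, so that
any $P$ consecutive terms include every such subset. We call $H_i$ the
{\em selector} of layer $i$. Ordering $X$ once and for all, we read the values of
its variables under an assignment $\beta$ as a string $H_i(\beta) \in \hh$.

A {\em gate} is a pair $(i,b)$ with a {\em layer} $0 \le i \le L$ and a
{\em lane} $b \in \hh$. There are at most $2^{6d}$ gates, so we can give them
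pairwise different blocks $B_{i,b}$. Write
$$
y_{i,b}\ :=\ \bigoplus_{x \in B_{i,b}} x\ .
$$
This is an abbreviation and not a new variable.

An assignment $\beta$ to $X$ now describes two objects. One is a circuit without
inputs: the gates in layer $0$ are the constant $1$, and gate $(i,b)$ is the
conjunction of $(i-1,b)$ and $(i-1,a)$ for $a = H_i(\beta)$. All its gates compute $1$.
The other is the table of the values $y_{i,b}(\beta)$. The following three groups of
constraints say that the table respects the circuit and still ends with $0$:
\begin{enumerate}

\item[$\delta$1.] For every lane $b$:
$$
y_{0,b} = 1\ .
$$

\item[$\delta$2.] For $1 \le i \le L$ and all lanes $a,b$:
$$
(H_i = a\ \wedge\ y_{i-1,a} = 1\ \wedge\ y_{i-1,b} = 1)\ \rightarrow\ y_{i,b} = 1\ .
$$

\item[$\delta$3.] For the all-zero lane $\bar 0$:
$$
y_{L,\bar 0} = 0\ .
$$

\end{enumerate}
The {\em scope} of a constraint is the union of the blocks and of the selector
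that it mentions. For each assignment to the scope that violates the constraint,
take the clause which has exactly the variables of the scope and is falsified by
this assignment. These are the {\em clauses of the constraint}, and $\dk$ consists
of the clauses of all constraints $\delta$1--$\delta$3.

\begin{lemma} \label{upper}
The set $\dk$ has $N$ clauses, where $2^d \le N \le 2^{9d}$, and their width is at
most $3d+h$. It has an R-refutation with at most $2^{9d}$ clauses.
\end{lemma}

\prf

There are at most $L 2^{2h} + 2^h + 1$ constraints, and every scope has at most
$3d+h$ variables. This gives the upper bounds on $N$ and on the width.
Group $\delta$1 alone has $2^h 2^{d-1} \geq 2^d$ clauses.

Suppose some clauses in a set $V$ of variables imply a constraint with scope inside
$V$. Then all clauses of the constraint can be derived from them in $2^{|V|+1}$
steps: weaken to clauses containing all variables of $V$, and resolve away the
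variables outside the scope.

Assume the clauses of $y_{i-1,c} = 1$ are available for all lanes $c$, and fix
$b$. For each $a$ use $\delta$2 to derive the clauses of
$H_i = a \rightarrow y_{i,b} = 1$, with $|V| \le 3d+h$. From all of these derive the
clauses of $y_{i,b} = 1$, with $|V| \le d+h$. Starting from $\delta$1 we reach
$y_{L,\bar 0} = 1$, and $\delta$3 then gives the empty clause. The number of steps
is $O(L 2^{3d+3h})$, which is below $2^{9d}$. Weakenings can be removed without
increasing it.

\qed

\section{Walks} \label{s2}

Put
$$
K := \left\lfloor \frac{d \log k}{20 \log\log k} \right\rfloor\ ,\qquad
m := \left\lceil \frac{8K}{\log k} \right\rceil\ ,\qquad
W := \frac{kd}{4}\ .
$$
For large $k$ we have $h + m \le K \le d \log k$.
From here until the proof of Theorem \ref{main} we fix, aiming at a contradiction, an
$r$-pool refutation of $\dk$ with $r \le 2^{d/3}$ and with at most $2^K$ nodes.

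Let $v$ and $u$ carry clauses. There is a {\em step} from $v$ to $u$ if
\begin{itemize}

\item $u$ is earlier than $v$ and $C_u \subseteq C_v$, or

\item $u$ is a child of $v$ and $C_u \subseteq C_v \cup \{x_v, \neg x_v\}$.

\end{itemize}
A {\em walk} is a sequence of nodes joined by steps. A walk always moves to an
earlier node, and the only variable that a step from $v$ can add to the clause is $x_v$.

Ancestors of a node will always be proper ancestors, listed from the root. An
ancestor $w$ of $v$ is {\em held} at $v$ if $x_w \in \var(C_v)$, and otherwise it is
{\em dropped} at $v$. Its {\em type} at $v$ is {\sf held} in the first case. In the
second case it is {\sf left} or {\sf right}, according to the subtree of $w$ that
contains $v$.

Given a partial assignment $\pi$, call a variable {\em fixed} if $\pi$ assigns it and
{\em free} otherwise. We use the same words for an inner node according to its
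variable. A node is {\em alive} if it carries a clause that $\pi$ does not satisfy.

\begin{lemma} \label{restr}
There is a partial assignment $\pi$ such that:
\begin{enumerate}

\item Every block has at most $d/4$ fixed variables.

\item The clause of every alive node has at most $W$ variables, and at most $2K$ of
them are fixed.

\item For every node carrying a clause, fewer than $m$ of its first $h+m$ dropped
ancestors (of all of them, if there are not that many) are fixed.

\end{enumerate}
\end{lemma}

\prf

Fix each variable independently with probability $p := k^{-1/2}$, to a uniformly
random value.

A given block violates item 1 with probability at most
$2^d p^{d/4} = 2^{d - (d \log k)/8}$, and there are $2^{6d}$ blocks.

A clause with more than $W$ variables stays unsatisfied with probability at most
$$
(1-p/2)^W \le e^{-d\sqrt{k}/8} \le 2^{-2K}\ .
$$
The probability that a given clause has more than $2K$ fixed variables and stays
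unsatisfied is also at most $2^{-2K}$, as is seen by first choosing which variables
are fixed.

Which ancestors are dropped at a node does not depend on $\pi$, and their variables
are pairwise different. So a given node violates item 3 with probability at most
$$
2^{h+m} p^m \le 2^K 2^{-4K}\ .
$$
As there are at most $2^K$ nodes, the sum of all these probabilities tends to $0$.

\qed

Fix such a $\pi$. We do not substitute it into the refutation, because that could cut
off subtrees in which useful clauses are learned. It serves only to say which nodes
our walks may visit. The blocks of the constant polynomials partition $X$, so by
item 1 at least $3n/4$ variables are free.

The next lemma is the only place where the shape of the refutation matters.

\begin{lemma} \label{labels}
One can give every alive node $v$ a label $\lambda(v)$, and assign to every label
$\lambda$ a set $Z(\lambda)$ of $h$ free variables, so that:
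\begin{enumerate}

\item No variable of $Z(\lambda(v))$ occurs in $C_v$, nor in $C_u$ for any step from
$v$ to $u$.

\item Along any walk through alive nodes the label changes fewer than $2^d$ times.

\end{enumerate}
\end{lemma}

\prf

List the ancestors of $v$, and cut the list right after the $h$-th ancestor that is
both free and dropped. If there is no such ancestor, keep the whole list. Let
$\omega(v)$ be the word formed by the types of the listed ancestors, and let $c(v)$
be the node that follows them on the path to $v$. Put
$$
\lambda(v)\ :=\ (c(v), \omega(v))\ .
$$
The label determines the listed ancestors and which of them are dropped.

Call the label {\em full} if $h$ listed ancestors are free and dropped. In that case let
$Z(\lambda(v))$ consist of their variables. These do not occur in $C_v$. They also differ
from $x_v$, since no variable is repeated on a branch. If the label is not full, then
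$c(v) = v$ and no other node has this label. In that case take any $h$ free variables
that do not occur in $C_v$ and differ from $x_v$. They exist because
$3n/4 > W + 1 + h$. Item 1 follows in both cases.

For item 2 fix a walk through alive nodes. It never returns to a tree that it has left,
so consider its part inside one tree. For a word $\omega$ let $I_\omega$ be the set of
moments at which the word of types of {\em all} ancestors of the current node begins
with $\omega$.

\medskip

\noindent
{\bf Claim:} {\em If $I_\omega$ is nonempty then it is an interval, and during it the walk
stays in the subtree of a single node $w_\omega$ of depth $|\omega|$.}

\medskip

This is clear for the empty word. Assume it for $\omega$ and put $w := w_\omega$.
The node $w$ is the last one of its subtree, so it can be visited only at the first
moment of $I_\omega$. At all other moments of $I_\omega$ the walk is strictly below $w$,
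where no node has the variable $x_w$. Hence a step between two such moments cannot add
a literal of $x_w$ to the clause.

Among these moments, therefore, those at which $w$ is held form an initial segment,
and the same literal of $x_w$ occurs throughout it. This literal is falsified by the path to the
current node, so it determines below which child of $w$ the walk is. The remaining moments
are spent first in the right subtree of $w$ and then in the left one, because the walk
moves backwards in post-order. This proves the claim for the three one-letter
extensions of $\omega$.

\medskip

By the claim, a label occurring in this part of the walk is determined by its word
$\omega$. If it is full, it is the current label exactly at the moments of $I_\omega$.
If it is not full, it occurs at one moment only. So no label returns once it has been left, and
it suffices to count the words $\omega(v)$ that occur.

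Split each of them into two subwords, one formed by the types of the free ancestors and one
by the types of the fixed ancestors. This pair determines the word. Indeed, let two
occurring words have the same pair, and suppose they have a common prefix $\omega$.
By the claim the prefix refers to the same ancestors in both words, so it uses up
equally long parts of the two subwords. If one word ends here, then both subwords are
exhausted and the other word ends too. Otherwise the next letter of each word is
the type of the same node $w_\omega$. It is read from the same place of the same
subword, so the next letters agree.

The free subword has at most $W$ letters {\sf held}, by item 2 of Lemma \ref{restr}, and at most
$h$ other letters. The number of such words is at most
$$
(W+h+1)(2W+2h+1)^h\ =\ 2^{O(k^2 \log k)}\ \le\ 2^{d/10}\ .
$$
The fixed subword has at most $2K$ letters {\sf held}. It has fewer than $m$ other
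letters. Otherwise, as at most $h$ listed ancestors are free and dropped, there would be $m$ fixed
ones among the first $h+m$ dropped ancestors, contrary to item 3 of Lemma \ref{restr}.
Its length is thus at most $3K$, and the number of such words is at most
$$
(3K+1)\, 2^m \sum_{i \le m} \binom{3K}{i}\ \le\ (3K+1) \left(\frac{6eK}{m}\right)^m
\ \le\ (3K+1)(3 \log k)^m\ \le\ 2^{d/2}\ .
$$
The last inequality holds because $m \log (3 \log k) = (2/5 + o(1))\, d$.

Summing over the trees, the walk meets at most $2^{d/3 + d/10 + d/2} < 2^d$ labels.

\qed

\section{The lower bound} \label{s3}

We shall construct a walk that violates item 2 of Lemma \ref{labels}. Say that a set $J$ of
variables {\em watches} a gate if it contains at least $d/2$ variables of the gate's
block. A clause $C$ watches the gates that $\var(C)$ watches.

\begin{lemma} \label{watch}
A set of at most $W+1$ variables watches at most $k$ gates.
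\end{lemma}

\prf

Note that $kt = 6k^3 \le d/2$. A set watching $k+1$ gates therefore has size at least
$$
(k+1)\frac{d}{2} - \binom{k+1}{2} t\ =\ \frac{(k+1)(d - kt)}{2}\ \geq\
\frac{(k+1)d}{4}\ >\ W+1\ .
$$

\qed

Along the walk we shall pretend that each lane $b$ has value $1$ below some height
$s(b)$ and value $0$ from that height on. The change of value at $s(b)$ is blamed on another lane,
one that the current clause does not watch.

Let $0 \le \ell \le L$. A {\em position of level $\ell$} at a node $v$ is a triple
$(\beta, M, s)$. Here $\beta$ is an assignment to all of $X$, $M$ is a set of at most
$k$ lanes, $s$ maps $M$ into $\{\ell+1, \dots, L\}$, and:
\begin{enumerate}

\item[(P1)] $\beta$ extends $\pi$ and falsifies $C_v$.

\item[(P2)] If $C_v$ watches the gate $(i,b)$, then $b \in M$, and $y_{i,b}(\beta) = 1$
iff $i < s(b)$.

\item[(P3)] If $a,b \in M$ and $s(a) \geq s(b)$, then $H_{s(b)}(\beta) \neq a$.

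\end{enumerate}
By (P1) a node with a position is alive.

\begin{lemma} \label{noaxiom}
If there is a position at $v$, then $C_v$ contains no clause of $\dk$.
\end{lemma}

\prf

Suppose $C_v$ contains a clause of some constraint. Then $\beta$ violates the constraint.
Moreover $\var(C_v)$ includes its scope, so (P2) applies to all gates that the constraint mentions.

A constraint from $\delta$1 is not violated since $0 < s(b)$, and the constraint
$\delta$3 is not violated since $s(\bar 0) \le L$. If a constraint from $\delta$2 is violated, then
$$
H_i(\beta) = a\ ,\qquad i-1 < s(a)\ ,\qquad i-1 < s(b) \le i\ .
$$
Hence $s(a) \geq s(b) = i$, which contradicts (P3).

\qed

\begin{lemma} \label{phase}
Assume there is a position of level $\ell \geq P$ at $v$. Then some walk through alive
nodes leads from $v$ to a node $v'$ such that $\lambda(v') \neq \lambda(v)$ and
there is a position of level $\ell - P$ at $v'$.
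\end{lemma}

\prf

Let $(\beta, M, s)$ be the position and put $Z := Z(\lambda(v))$. Choose a layer $j$ with
$$
\ell - P < j \le \ell\ \ \mbox{ and }\ \ H_j = Z\ .
$$
Extend $s$ to all lanes by $s(b) := j$ for $b \notin M$. Thus $M$ consists exactly of the
lanes of height greater than $j$. The {\em intended value} of a gate $(i,b)$ is $1$ if
$i < s(b)$ and $0$ otherwise.

For each pair $a,b \in M$ with $s(a) \geq s(b)$ use (P3) to choose one variable of $H_{s(b)}$ whose
value under $\beta$ differs from the corresponding bit of $a$. Let $T$ be the set of the
chosen variables, so $|T| \le k^2$.

Call an assignment to $X$ {\em good} for a node $u$ if it
\begin{itemize}

\item extends $\pi$ and falsifies $C_u$,

\item agrees with $\beta$ on $T$, and

\item gives every gate watched by $C_u$ its intended value.

\end{itemize}
In particular, $\beta$ is good for $v$. A node with a good assignment is alive, so its
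clause has at most $W$ variables.

\medskip

\noindent
{\bf Claim 1:} {\em If $\gamma$ is good for $u$ and no variable of $Z$ occurs in $C_u$, then
there is a position of level $\ell - P$ at $u$.}

\medskip

Let $M'$ be the set of lanes of the gates watched by $C_u$. By Lemma \ref{watch} there are
at most $k$ such gates, so $|M'| \le k$. Consider the assignments that agree with $\gamma$
outside $Z$ and on $T$, and give each of these gates the same value as $\gamma$ does.
They are the solutions of a system of at most $k^2 + k$ linear equations over
$\mathbb{F}_2$ in the $h$ variables of $Z$, and $\gamma$ is one solution. So there are at least
$$
2^{h - k^2 - k}\ =\ 2^{k^2 - k}\ >\ k
$$
of them, and they give pairwise different values to $H_j = Z$. Choose one, $\gamma'$, with
$H_j(\gamma') \notin M'$.

We check that $\gamma'$, $M'$ and the restriction of $s$ to $M'$ form a position of level
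$\ell - P$. All heights are at least $j > \ell - P$. Condition (P1) holds because the
variables of $Z$ are free and do not occur in $C_u$. Condition (P2) holds because the watched
gates keep their intended values. For (P3) take $a,b \in M'$ with $s(a) \geq s(b)$. If
$s(b) = j$, then $H_j(\gamma') \neq a$ by the choice of $\gamma'$. If $s(b) > j$, then both
$a$ and $b$ belong to $M$, and the variable put into $T$ for this pair shows that
$H_{s(b)}(\gamma') \neq a$.

\medskip

\noindent
{\bf Claim 2:} {\em If $\gamma$ is good for $u$ and $C_u$ contains no clause of $\dk$, then
there is a step from $u$ to a node that has a good assignment.}

\medskip

If $C_u$ is justified by (b), step to the earlier node in question. Its clause is a subset
of $C_u$, so $\gamma$ is good for it.

Otherwise $C_u$ is justified by (c). Put $J := \var(C_u) \cup \{x_u\}$. By Lemma \ref{watch},
$J$ watches at most $k$ gates. Let $g$ be one of them that $C_u$ does not watch. More than
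$d/2$ variables of its block lie outside $\var(C_u)$. At most $d/4$ of these are fixed,
at most $k^2$ lie in $T$, and at most $kt$ lie in the blocks of the other gates watched by
$J$. Since
$$
d/4 + k^2 + kt\ <\ d/2\ ,
$$
some variable of the block remains. Flip its value if $g$ does not have its intended value.
This affects neither $\pi$, nor $C_u$, nor $T$, nor any other gate watched by $J$.
After treating every such $g$ we have an assignment $\gamma'$ that is good for $u$ and gives
all gates watched by $J$ their intended values.

Let $u'$ be the child of $u$ whose edge is marked by the value $\gamma'(x_u)$. We have
$C_{u'} \subseteq C_u \cup \{x_u, \neg x_u\}$, and $C_{u'}$ is falsified by $\rho_{u'}$. Hence
$\gamma'$ falsifies $C_{u'}$. As $\var(C_{u'}) \subseteq J$, the assignment $\gamma'$ is good for $u'$.

\medskip

Now walk from $v$, maintaining that the current node has a good assignment and that its
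clause has no variable from $Z$. This is true at $v$ by item 1 of Lemma \ref{labels}. Suppose it is true at a
node $u$ with $\lambda(u) = \lambda(v)$. By Claim 1 and Lemma \ref{noaxiom}, $C_u$ contains
no clause of $\dk$. So Claim 2 provides a step to a node with a good assignment, and the
clause of that node has no variable from $Z$, again by item 1 of Lemma \ref{labels}.

Every walk is finite, so we must arrive at a node $v'$ with a different label.
Claim 1 applies to $v'$ as well and gives the required position.

\qed

\begin{theorem} \label{main}
Let $k$ be sufficiently large, $d = k^4$ and $r \le 2^{d/3}$. Then every $r$-pool refutation of
$\dk$ has size greater than $2^K$, where
$$
K\ =\ \left\lfloor \frac{d \log k}{20 \log\log k} \right\rfloor\ .
$$
\end{theorem}

\prf

Suppose not, and take the refutation, $\pi$ and the labels from Section \ref{s2}. At a node carrying
the empty clause there is a position of level $L$: take any $\beta$ extending $\pi$ and
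$M = \emptyset$. Since $L = 2^d P$, we can apply Lemma \ref{phase} $2^d$ times in a row.
The resulting walk passes through alive nodes and its label changes at least $2^d$ times.
This contradicts Lemma \ref{labels}.

\qed

By Lemma \ref{upper} we have $d \le \log N \le 9d$. Hence $\log k = \Theta(\log\log N)$
and $2^{d/3} \geq N^{1/27}$. Together with Lemma \ref{contain} this gives the separation.

\begin{corollary} \label{sep}
The sets $\dk$, of $N$ clauses of width $O(\log N)$, have R-refutations of size at most $N^9$.
Their refutations in pool resolution, in regWRTI and in regWRTL have size
$$
N^{\Omega(\log\log N / \log\log\log N)}\ ,
$$
and so do their $r$-pool refutations for all $r \le N^{1/27}$.

In particular, none of the three systems polynomially simulates R.
\end{corollary}

It is proved in \cite{BHJ} that regWRTI polynomially simulates the backtracking algorithms
defined there which learn clauses by unit propagation, greedy or not, and that regWRTL
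polynomially simulates the more general algorithm DLL-Learn. All these algorithms
therefore need superpolynomial time on $\dk$, however they choose variables, values and the clauses to learn.

Our last statement shows why every variable of $\dk$ had to occur in selectors. Its
proof is a form of the variable extension method of \cite{HBPV,BHJ}.

\begin{corollary} \label{closed}
The systems regWRTI and regWRTL are not closed under restrictions: substituting constants for
variables can increase the size of the shortest refutation superpolynomially.
\end{corollary}

\prf

Take an R-refutation of $\dk$ with $S \le N^9$ derived clauses. Add to $\dk$ the unit clauses
$\{z_1\}, \dots, \{z_e\}$ in new variables, where $e := \lceil \log (S+1) \rceil$. Branch on
all the $z_i$, leaving the all-ones branch to the end. On each other branch some unit
clause is false, and it can close any leaf below.

Below the $i$-th of these branches, for $i \le S$, follow a path falsifying the $i$-th derived
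clause and close the side branches by the unit clause. At the end of the path branch on the
resolved variable, and put the two premises at the two leaves. The $i$-th clause is thus derived
from two leaves, so regWRTI admits it as a lemma. Close the unused branches by unit
clauses and the all-ones branch by the empty clause, which is by now a lemma. The rule
recalled in the proof of Lemma \ref{contain} determines the clauses at all remaining nodes.

This is a regWRTI refutation of size $O(nS)$. Substituting $1$ for all $z_i$ turns the
extended set back into $\dk$, to which Corollary \ref{sep} applies.

\qed

\section{Concluding remarks}

The size of the gap is dictated by the count of fixed subwords in Lemma \ref{labels}.
The walk cannot change a fixed variable, so a dropped fixed ancestor helps the refutation in the
same way as a variable $z_i$ in Corollary \ref{closed}. A sparser restriction makes
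such ancestors rarer, but it leaves wider clauses alive. Our argument needs a clause to
watch fewer than $h$ gates, and this keeps $1/p$ polynomial in $\log N$.

Lemma \ref{labels} also uses that the two edges leaving a node give opposite values to
one variable. A solver that learns an asserting clause may jump back and then set a variable
different from the one whose decision it has just undone. Theorem \ref{main} applies to a model of
such solvers only to the extent that the model is simulated by pool refutations, and we claim
nothing beyond that.

We leave two questions open:
\begin{enumerate}

\item Is R exponentially stronger than regWRTL? Can the two be separated superpolynomially by
clauses of constant width?

\item Are the sets $\dk$ also hard for solvers that never restart but may assert any literal
implied by a learned clause after a backjump?

\end{enumerate}

\end{document}
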